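\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\tu}{\widetilde{u}}
\newcommand{\Div}{\operatorname{Div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Schr\"odinger maps into almost Hermitian manifolds]
{Global Schr\"odinger maps from the plane into almost Hermitian manifolds: data of small energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the initial-value problem
\[
\partial_tu=J(u)\tau(u)\ \text{ on }\R\times\R^2,\qquad u(0)=u_0,
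\]
for maps into an arbitrary compact almost Hermitian manifold. We prove that smooth data of small energy have global smooth solutions, which scatter in the energy norm. For a general target the equation has quadratic terms with three-wave resonances, and the usual estimates for these terms diverge logarithmically. We remove the divergence by means of a Kakeya inequality for the mass-momentum tensors of the interacting waves. The same estimate gives scattering for a class of resonant quadratic Schr\"odinger equations with small data in $L^2(\R^2)$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(\N,g,J)$ be a compact almost Hermitian manifold of real dimension $2d$. Thus $J^2=-1$ and $J$ is an isometry. We assume neither that $J$ is integrable nor that $g(J\cdot,\cdot)$ is closed. Embed $\N$ isometrically in a Euclidean space and extend $J$ by zero on the normal spaces. The tension field $\tau(u)$ is the tangential part of $\Delta u$, so the Schr\"odinger map problem reads
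\begin{equation}\label{SM}
\begin{cases}
\partial_tu=J(u)\Delta u\quad\text{on }\R\times\R^2,\\
u(0)=u_0.
\end{cases}
\end{equation}
Since $J$ is skew, the energy $\|\nabla u(t)\|_{L^2}^2$ is conserved. It is also invariant under scaling. The question treated here is whether small energy implies global regularity for every such target.

For $p\in\N$ let $H^\infty_p$ be the set of maps $u:\R^2\to\N$ such that $u-p\in H^\sigma$ for all $\sigma$.

\begin{theorem}\label{main} (Global regularity and scattering)
There is $\eps_0(\N)>0$ such that, if $u_0\in H^\infty_p$ and $\|\nabla u_0\|_{L^2}\le\eps_0(\N)$, then \eqref{SM} has a unique solution $u\in C(\R;H^\infty_p)$. It satisfies
\[
\|\nabla u\|_{L^4(\R\times\R^2)}\lesssim\|\nabla u_0\|_{L^2},
\]
and there are $\phi_\pm\in\dot H^1(\R^2;T_p\N)$ with
\[
\lim_{t\to\pm\infty}\|\nabla(u(t)-e^{tJ(p)\Delta}\phi_\pm)\|_{L^2}=0.
\]
Moreover, given $\sigma_1\ge4$, if $\|\nabla u_0\|_{L^2}\le\eps_0(\N,\sigma_1)$ then
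\begin{equation}\label{unif}
\sup_{t\in\R}\|\nabla u(t)\|_{\dot H^\sigma}\lesssim_{\sigma_1}\|\nabla u_0\|_{\dot H^\sigma},\qquad 0\le\sigma\le\sigma_1.
\end{equation}
\end{theorem}

For $\N=\mathbb S^2$, global regularity at small energy is the theorem of Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}. Li \cite{Li} extended it to compact K\"ahler targets. Local solutions were constructed for K\"ahler targets in \cite{DW,Mc}, and for almost Hermitian targets by Chihara \cite{Ch}. We do not address continuous dependence on the data in the energy norm.

The K\"ahler condition changes the nature of the problem. In normal coordinates at a point of $\N$ the equation is
\[
\partial_tz=i\Delta z+(\nabla_zJ)\Delta z+\text{cubic and higher terms}.
\]
When $\nabla J=0$ it is cubic. In general the quadratic term has components of types $\bar z\Delta\bar z$ and $z\Delta\bar z$. The first is nonresonant. The second is resonant whenever the three frequencies form a right triangle whose hypotenuse is the frequency of $z$, and its symbol does not vanish there. It is present for every Hermitian metric which is not K\"ahler, for instance on a Hopf surface.

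Resonant quadratic terms are usually handled through pointwise decay, which requires localized data. See \cite{GMS,IKS,Liu} for quadratic Schr\"odinger equations in two dimensions, and \cite{Wa} for terms of type $z\bar z$ in three dimensions. The global theorem for nonlocalized gravity waves in \cite{IPT} concerns a dispersion relation without nontrivial three-wave resonances. Our second theorem isolates what we prove about such resonances.

Call a bilinear Fourier multiplier $B$ \emph{balanced} if, for all Littlewood--Paley projections, $P_kB(P_{k_1}f,P_{k_2}g)$ equals
\[
2^{\min(k,k_1,k_2)}\int P_k\big(P_{k_1}f(\cdot-h_1)\,P_{k_2}g(\cdot-h_2)\big)\,dm(h_1,h_2)
\]
for measures $m=m_{k,k_1,k_2}$ of uniformly bounded mass. An example is given by the symbol $|\xi||\eta||\xi+\eta|/(|\xi|^2+|\eta|^2)$.

\begin{theorem}\label{model} (Resonant quadratic equations)
Let $B_1,B_2,B_3$ be balanced. For every sufficiently small $\psi_0\in L^2(\R^2)$ the problem
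\[
(i\partial_t+\Delta)\psi=B_1(\psi,\psi)+B_2(\psi,\bar\psi)+B_3(\bar\psi,\bar\psi),\qquad\psi(0)=\psi_0,
\]
has a global solution which scatters in $L^2$. The map $\psi_0\mapsto\psi\in L^\infty_tL^2_x$ is Lipschitz.
\end{theorem}

There are two main difficulties. The first is a logarithm. Three resonant waves have transversal space-time velocities, so the nonlinear Loomis--Whitney inequality \cite{BCW,BHT} applies. It gives the same bound for each dyadic modulation, and there are infinitely many of these. We therefore need to control solutions along tubes. Sums of spaces adapted to moving frames were used to replace missing endpoint estimates in \cite{Tat} and \cite{BIKT}. Here we ask that $|u|^2$ be dominated by the density of a positive tensor whose divergence is a finite measure, up to a second order error. Serre's compensated integrability \cite{Se} then yields inequalities of multilinear Kakeya type. For those inequalities and for induction on scales see \cite{BCT,Gu}. Related recent work includes \cite{DP,X1,X2}.

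Because of the second order error, Serre's inequality only passes from a scale $r$ to the scale $r^2$, and iteration brings back a logarithm. We avoid this by using curvature. By Tao's bilinear restriction theorem \cite{Ta2}, the waves need to be resolved below the scale $r$ only near $r^{O(1)}$ instants of time. On such sparse sets a bounded number of iterations suffices.

The second difficulty is that the target has no preferred coordinates, and maps of small energy need not stay in a chart. We use a variant of Tao's caloric gauge \cite{Ta3}, which was first applied to Schr\"odinger maps in \cite{BIKT}. The heat flow is replaced by a linear smoothing, and the frame is transported by a Hermitian connection.

\section{The gauge and the dyadic equations}\label{gauge}

For $s\in\R$ let $P_{\le s}$ be a smooth radial cutoff to frequencies $|\xi|\lesssim2^s$. Put $P_k=P_{\le k}-P_{\le k-1}$, $u_k=P_ku$ and $u_{\le s}=P_{\le s}u$; the symbol $u_0$ is reserved for the data. Let $\tP_k$ be a slightly wider projection with $\tP_kP_k=P_k$. We begin with the local theory in the form we need.

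\begin{lemma}\label{local}
If $u_0\in H^\infty_p$ has small energy, then \eqref{SM} has a unique local solution in $C(I;H^\infty_p)$. It continues as long as $\|\nabla u\|_{H^4}$ is bounded.
\end{lemma}

\begin{proof}
Let $P(u)$ be the tangential projection. As in \cite{DW,Ch}, it suffices to prove bounds uniform in $\alpha\in[0,1]$ for $\partial_tu=(J+\alpha P)\Delta u$, which is parabolic for $\alpha>0$. The energy does not increase, and $\frac d{dt}\|u-p\|_{L^2}^2\lesssim\|\nabla u\|_{L^2}^2$.

The function $v=\partial_t^mu$ solves $\partial_tv=(J+\alpha P)\Delta v+f$. Here $\nabla f$ consists of products of spatial derivatives of $u$ of total order $2m+3$, none of order above $2m+1$. Pairing with $\Delta v$ and using the Gagliardo--Nirenberg inequalities gives
\[
\tfrac d{dt}\|\nabla v\|_{L^2}^2\le C_m(\|\nabla u\|_{W^{1,\infty}})\|\nabla u\|_{H^{2m}}^2.
\]
Both $\nabla v-(J+\alpha P)^m\nabla\Delta^mu$ and the normal part of $\nabla\Delta^mu$ consist of products of at least two derivatives, of total order $2m+1$. Their $L^2$ norms are bounded by $C_m\|\nabla u\|_{L^2}\|\nabla^{2m+1}u\|_{L^2}$, and also by $C_m(\|\nabla u\|_{L^\infty})\|\nabla u\|_{H^{2m-1}}$. The first bound closes the estimate for $m=2$, and the second, with interpolation, closes it for $m>2$. Finally, the difference $v$ of two solutions satisfies $\frac d{dt}\|v\|_{H^1}^2\lesssim\|v\|_{H^1}^2$, again because $J$ is skew.
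\end{proof}

Let $u$ be a solution on $I=[0,T]$ with $\|\nabla u\|_{L^2}\le\eps\ll1$. By Poincar\'e's inequality $u_{\le s}$ stays within $O(\eps)$ of $\N$. Let $\Pi$ be the nearest point projection and put $\tu_s=\Pi(u_{\le s})$. Then $\tu_s\to p$ exponentially as $s\to-\infty$. We extend $\Pi$ and $J=J\circ\Pi$ smoothly to the ambient space.

The connection $\nabla'=\nabla-\frac12J\nabla J$ preserves $g$ and $J$. Fix a unitary frame $e_{-\infty}:\C^d\to T_p\N$ and transport it by $\nabla'$ along $s\mapsto\tu_s(t,x)$. This gives isometries $e_s:\C^d\to T_{\tu_s}\N$, whose transposes satisfy $e_s^*J(\tu_s)=ie_s^*$. With $\partial_0=\partial_t$ and $R'$ the curvature of $\nabla'$, the connection coefficients are
\begin{equation}\label{Aform}
A_\alpha(s)=e_s^*\nabla'_\alpha e_s=\int_{-\infty}^se_r^*R'(\partial_r\tu_r,\partial_\alpha\tu_r)e_r\,dr,\qquad\alpha=0,1,2.
\end{equation}
Writing $G_s=(u_{\le s},e_s)$, we have
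\begin{equation}\label{de}
\partial_\alpha e_s=e_sA_\alpha(s)+\Gamma(G_s)[\partial_\alpha u_{\le s}],\qquad\partial_se_s=\Gamma(G_s)[\partial_su_{\le s}],
\end{equation}
where $\Gamma$ is smooth and is linear in the bracket. If $e$ is a unitary frame at $y\in\N$ and $X\in T_y\N$, then
\begin{equation}\label{anti}
e^*\,dJ(y)[X]\,e\quad\text{and}\quad(\Gamma(y,e)[X])^*e\quad\text{are antilinear on }\C^d.
\end{equation}
Indeed, these matrices represent $\nabla_XJ$ and $-\frac12J\nabla_XJ$, which anticommute with $J$.

Our unknowns are $z_k=\tP_k(e_k^*u_k)$. By \eqref{SM},
\begin{equation}\label{zeq}
\begin{split}
(\partial_t-i\Delta)z_k=\tP_k\Big(&e_k^*\big[P_k(J(u)\Delta u)-J(\tu_k)\Delta u_k\big]\\
&-2i\nabla e_k^*\cdot\nabla u_k+(\partial_te_k^*-i\Delta e_k^*)u_k\Big).
\end{split}
\end{equation}

\section{Function spaces}

Write $\LL=i\partial_t+\Delta$, and let $\D f$ solve $\LL u=f$, $u(0)=0$. Functions on $I$ are extended by zero unless stated otherwise. No constant depends on $I$. Lebesgue norms are over space-time by default, and $u^\pm$ stands for $u$ or $\bar u$. The operators $Q_L$, $Q_{\le L}$, $Q_{>L}$ are smooth cutoffs in the modulation $\tau+|\xi|^2$.

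We use the spaces $U^r$ and $V^2$ adapted to $e^{it\Delta}$, and the following facts from \cite{KT,HHK}:
\begin{gather*}
\|u\|_{L^\infty L^2}+\|u\|_{L^4}+\sup_LL^{1/2}\|Q_{>L}u\|_{L^2}\lesssim\|u\|_{V^2}\lesssim\|u\|_{U^2},\\
\|u\|_{U^2}\lesssim\sum_LL^{1/2}\|Q_Lu\|_{L^2}\ \ (u\in L^2),\qquad\|\D f\|_{V^2}\lesssim\sup_{\|\phi\|_{U^2}\le1}\Big|\int_If\bar\phi\Big|.
\end{gather*}
Also, if $\|u\|_{V^2}\le1$, then $u=\sum_{m\ge0}u^{(m)}$, where $u^{(m)}$ is piecewise a free wave, with $O(4^m)$ pieces of $L^2$ norm $O(2^{-m})$. In particular $\|u^{(m)}\|_{L^4}\lesssim2^{-m/2}$.

\subsection*{Weights}
The \emph{weight} of a parallelepiped centered at $0$ is the function $\langle y\rangle^{-D_0}$, written in coordinates in which the parallelepiped is a unit cube, and normalized in $L^1$. We start with $D_0=10^4$. The exponent may decrease from the left side of an inequality to the right side, and it always stays above $100$. The weight of a spatial square of side $\lambda^{-1}$ is denoted by $K_\lambda$. For a weight $K$ put
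\[
[f,g]_K=\int(K*|f|^2)^{1/2}(K*|g|^2)^{1/2}\,dx\,dt.
\]
Let $\mathcal Q_\lambda$ be the grid of frequency squares of side $\lambda$, with a smooth partition of unity $P_q$. Let $\tP_q$ and $P_q^\sharp$ be the sums of the $P_{q'}$ with $q'\subset15q$ and $q'\subset41q$, respectively. We use three standard forms of local orthogonality.
\begin{itemize}
\item[(W1)] $\sum_{q\in\mathcal Q_\lambda}|P_qf|^2\lesssim K_\lambda*|f|^2$. If a bounded symbol $m$ is smooth on the scale dual to $K$, then $K*|m(D)f|^2\lesssim K*|f|^2$.
\item[(W2)] Up to a constant, $[f,g]_K$ increases when the parallelepiped is enlarged, in space or in time.
\item[(W3)] For a space-time weight, $[f,g]_K\lesssim|\int g\bar h|$ for some $h$ with $K*|h|^2\lesssim K*|f|^2$.
\end{itemize}
Here (W2) is the Cauchy--Schwarz inequality. For (W3), tile space-time by the parallelepiped and let $h$ be a suitable multiple of $g$ on each tile.

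\subsection*{The tube norms}
Fix a large absolute constant $C_0$, and then a small dyadic constant $c$. Greek indices run over $0,1,2$ and Latin indices over $1,2$.

\begin{definition}
A \emph{current} is an integrable field $T$ of positive semidefinite symmetric $3\times3$ matrices on $\R^{1+2}$, with density $\rho=T_{00}$, such that
\[
\partial_\beta T_{\alpha\beta}=\sigma_\alpha+\partial_j\partial_kB_{\alpha jk},\qquad T_{11}+T_{22}+|B|\le C_0\rho,
\]
where $\sigma$ is a finite measure, called the source. For $F\ge0$ let $|F|_*$ be the infimum of $\|\sigma\|$ over currents with $\rho\ge F$. For a square $q$ with center $\xi_q$ and side $\lambda$ let
\[
|F|_q=\big|\lambda^{-2}F(\lambda^{-2}t,\lambda^{-1}x+2\lambda^{-2}t\xi_q)\big|_*,\qquad Y_\lambda(u)^2=\sum_{q\in\mathcal Q_\lambda}\big||P_qu|^2\big|_q.
\]
The space $S_k$ consists of the functions on $I\times\R^2$ with spatial spectrum in $\{2^{k-3}\le|\xi|\le2^{k+3}\}$ for which
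\[
\|u\|_{S_k}=\|u\|_{V^2}+\sup_{\lambda\le c2^k,\ \lambda\text{ dyadic}}(\lambda2^{-k})^{3/16}Y_\lambda(u)<\infty.
\]
\end{definition}

Currents form a convex cone which is invariant under translations. Hence $Y_\lambda$ is a translation invariant, countably subadditive norm. Every current satisfies $\int\rho(t,x)\,dx\le\|\sigma\|$ for almost every $t$.

\begin{lemma}\label{Ylemma}
Let $\LL u=f$ on $I$ and $\lambda_0\le\lambda$. Then $Y_\lambda(1_Iu)\lesssim\|u\|_{U^2}$, and
\begin{align}
Y_\lambda(1_Iu)^2&\lesssim\|u\|_{L^\infty L^2}^2+[1_Iu,f]_{K_\lambda},\label{Y1}\\
Y_\lambda(1_Iu)^2&\lesssim\|u\|_{L^\infty L^2}^2+\lambda_0^{-4}\|f\|_{U^2}^2+\sum_{q\in\mathcal Q_{\lambda_0}}[1_I\tP_qu,P_qf]_{K_{\lambda_0}}.\label{Y2}
\end{align}
If $w\in L^2(\R^{1+2})$ has spatial spectrum in $100q$ and modulation $O(R^{-1})$, then
\begin{equation}\label{Y3}
\big||w|^2\big|_q\lesssim R^{-1}\|w\|_{L^2}^2.
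\end{equation}
\end{lemma}

\begin{proof}
By scaling and Galilean invariance we work with one unit square at the origin. Let $\LL v=g$, with bounded spectrum. Put $Z=(v,-2i\nabla v)$ and $T^0=\Re(Z\otimes\bar Z)\ge0$. The mass and momentum identities are
\[
\partial_\beta T^0_{0\beta}=2\Im(\bar vg),\qquad\partial_\beta T^0_{j\beta}=\partial_j\Delta|v|^2+2\Re(\bar g\partial_jv-\bar v\partial_jg).
\]
Thus $T=1_IK_1*T^0$ is a current, with $C_0/2$ in place of $C_0$, and $\rho=1_IK_1*|v|^2\gtrsim1_I|v|^2$. Its source consists of two jumps at the ends of $I$ and a function $\sigma$ with
\[
|\sigma|\lesssim\rho^{1/2}(K_1*|g|^2)^{1/2}.
\]
Summing over squares and using (W1) gives \eqref{Y1}. Taking $g=0$ and summing over the steps of an atom gives the $U^2$ bound, again with currents of constant $C_0/2$. Omitting $1_I$ gives \eqref{Y3}.

For \eqref{Y2}, split $\sigma$ at spatial frequency $\lambda_0$. In the low frequency part, $P_qg$ meets only $\tP_qv$. Its $L^1$ norm is therefore controlled by the last sum in \eqref{Y2}. The high frequency part is $\Delta B'$, where $B'=\lambda_0^{-2}\kappa*\sigma$ and $\|\kappa\|_{L^1}\lesssim1$. Choose $\theta$ with $\theta\|\kappa\|_{L^1}=1/2$. Then
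\[
|B'|\le\theta|\kappa|*\rho+C\lambda_0^{-4}|\kappa|*K_1*|1_Ig|^2.
\]
Let $\nu=\sum_{m\ge0}(\theta|\kappa|)^{*m}$, so that $\theta|\kappa|*\nu\le\nu$. Let $T_g$ be the current for $|1_Ig|^2$ given by the $U^2$ bound. The density of
\[
\nu*T+C\lambda_0^{-4}\,\nu*|\kappa|*K_1*T_g
\]
dominates $|\nu*B'|$. So this tensor is a current in which $\nu*B'$ is counted as part of $B$. This proves \eqref{Y2}.
\end{proof}

To handle cubic terms we define, for any function $\varphi$,
\[
\|\varphi\|_{B_k}=\sup_{\|v\|_{S_k}\le1}\|\varphi v\|_{L^2}+\sup_{\|F\|_{L^2}\le1}\|\D\tP_k(F\varphi)\|_{S_k}.
\]
This norm is invariant under spatial translations and is monotone in $|\varphi|$.

\section{Outline of the proof}

The theorems follow from three propositions.

\begin{proposition}\label{linear} (Linear and bilinear estimates)
We have
\begin{equation}\label{L43}
\|\D\tP_kf\|_{S_k}\lesssim\|f\|_{L^{4/3}},
\end{equation}
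and consequently $\|\varphi\|_{B_k}\lesssim\|\varphi\|_{L^4}$. If $l\le k$, then
\begin{equation}\label{Bk}
\|v\|_{B_k}\lesssim2^{(l-k)/2}\|v\|_{S_l}.
\end{equation}
\end{proposition}

A function $a$ on $I\times\R^2$ is a \emph{coefficient at frequency $\mu$} if it has spatial spectrum in $\{|\xi|\le c\mu\}$ and
\[
\|a\|_{L^\infty}+\|\nabla a\|_{L^4}+\mu^{-1}\|\partial_ta\|_{L^4}\lesssim1.
\]

\begin{proposition}\label{quad} (Quadratic estimates)
(a) Let $\mu$ and $\nu$ be the smallest and the largest of $2^k,2^{k_1},2^{k_2}$, and let $a$ be a coefficient at frequency $\mu$. Then
\[
\|\D\tP_k(a\,v_1^\pm v_2^\pm)\|_{S_k}\lesssim\mu^{-1}(\mu/\nu)^{1/10}\|v_1\|_{S_{k_1}}\|v_2\|_{S_{k_2}}.
\]
(b) Let $a_l$ be coefficients at frequency $2^l$, let $|k'-k|\le2$, and let $C$ be large. Then
\[
\Big\|\D\tP_k\Big(\sum_{l\le k-C}a_lv_l^\pm\,\bar w\Big)\Big\|_{S_k}\lesssim2^{-k}\Big(\sum_l\|v_l\|_{S_l}^2\Big)^{1/2}\|w\|_{S_{k'}}.
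\]
\end{proposition}

We organize the bootstrap with frequency envelopes, as in \cite{Ta1,BIKT}. Fix $\delta=1/100$ and an integer $\sigma_1\ge4$. Consider positive sequences with
\begin{equation}\label{env}
\begin{gathered}
\sum_kc_k^2\le\eps^2,\qquad c_k\le2^{\delta|k-j|}c_j,\\
2^{-(\sigma_1+1)(k-j)}d_j\le d_k\le2^{\delta(k-j)}d_j\qquad(j\le k).
\end{gathered}
\end{equation}
The choice $d_k=c_k$ is allowed.

\begin{proposition}\label{boot} (Bootstrap estimate)
Let $u$ be as in Section \ref{gauge}, with $\eps$ small depending on $\N$ and $\sigma_1$. Assume \eqref{env} and $\|z_k\|_{S_k}\le2^{-k}\min(c_k,d_k)$. Then
\begin{align}
\|u_k\|_{L^\infty L^2\cap L^4}&\lesssim2^{-k}d_k,\label{out1}\\
\|z_k\|_{S_k}&\lesssim\|P_ku_0\|_{L^2}+\eps2^{-k}d_k.\label{out2}
\end{align}
\end{proposition}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Replacing $J$ by $-J$ reverses time, so we take $t\ge0$. Put
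\[
\gamma_k(\sigma)=2^{-\sigma k}\sup_j2^{-\delta|k-j|}2^{(\sigma+1)j}\|P_ju_0\|_{L^2},\qquad M_\sigma(T)=\sup_k\frac{2^k\|z_k\|_{S_k([0,T])}}{\gamma_k(\sigma)}.
\]
On compact parts of the lifespan, smoothness gives $\|\LL z_k\|_{L^\infty L^2}\le C(u)2^{-k}\gamma_k(\sigma)$. Hence $M_\sigma(T)$ is finite. By the $U^2$ bound in Lemma \ref{Ylemma} we also have, as $\eta\to0$ and locally uniformly in $T$,
\[
M_0(\eta)\le C+o(1),\qquad M_0(T+\eta)\le CM_0(T)+o(1).
\]
If $M_0(T)\le\eps_0^{-1/2}$, then \eqref{out2} with $c_k=d_k=\eps_0^{-1/2}\gamma_k(0)$ gives $M_0(T)\lesssim1$. Advancing in small time steps, we get $M_0\lesssim1$ on the whole lifespan.

Next take $d_k=M_\sigma(T)\gamma_k(\sigma)$. Then \eqref{out2} gives $M_\sigma\lesssim1+\eps M_\sigma$, so $M_\sigma\lesssim1$. Now \eqref{out1} yields the $L^4$ bound and \eqref{unif}. The case $\sigma_1=4$ and Lemma \ref{local} show that $u$ is global.

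The $V^2$ bounds are uniform in $T$. So $e^{-it\Delta}z_k(t)$ has a limit $z_k^+$ in $L^2$, and $\|z_k^+\|_{L^2}\lesssim2^{-k}\gamma_k(0)$. Each $u_k$ is in $L^4$ and is uniformly Lipschitz in $(t,x)$, so $\|u_k(t)\|_{L^\infty}\to0$. Since $\sum_k\gamma_k(0)<\infty$ for $u_0\in H^\infty_p$, it follows that $\sum_k\|u_k(t)\|_{L^\infty}\to0$. Therefore $e_k(t)\to e_{-\infty}$ uniformly. Lemma \ref{linz} below then gives $\|u_k(t)-e_{-\infty}z_k(t)\|_{L^2}\to0$ for each $k$. Scattering follows with $\phi_+=e_{-\infty}\sum_kz_k^+$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{model}]
Use the norm $(\sum_k\|P_k\psi\|_{S_k}^2)^{1/2}$. By Proposition \ref{quad}(a) with $a=1$, the bilinear maps $\D B_i$ are bounded in this norm, uniformly in $I$. The contraction principle gives the solution and the Lipschitz dependence. The $V^2$ bounds give scattering.
\end{proof}

\section{Expansion of the nonlinearity: proof of Proposition \ref{boot}}

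In this section $f=O(\varphi_1\cdots\varphi_m)$ means that $|f|$ is bounded by a constant times an average of products of spatial translates of $|\varphi_1|,\dots,|\varphi_m|$. All our norms are translation invariant, so these averages are harmless. Let $N=\sigma_1+20$ and $\omega(j)=\min(2^{j/16},2^{Nj})$, and put
\[
H_k=\sum_m\omega(m-k)|u_m|,\qquad E_l=\sum_{m\ge l}H_m+2^{-l}\big(|\nabla u_{\le l}|+|A_1(l)|+|A_2(l)|\big).
\]
The energy bound and \eqref{Aform} give $|u_m|+2^{-m}|\nabla G_m|\lesssim\eps$. By \eqref{de}, for $m\ge l$,
\begin{equation}\label{osc}
|G_m(x-h)-(\tu_l,e_l)(x)|+|u(x-h)-\tu_l(x)|=\langle2^lh\rangle\,O(E_l).
\end{equation}

\begin{lemma}\label{linz}
For every smooth $F$ we have $P_kF(u)=dF(\tu_k)e_kz_k+r_k$, where $r_k=O(E_kH_k)$ and also $r_k=O(\eps H_k)$.
\end{lemma}

\begin{proof}
Let $v=u_{\le k-5}$ and write $F(u)=F(v)+dF(v)(u-v)+O(|u-v|^2)$. The last term obeys both bounds, because $|u-v|^2\lesssim\eps\sum_{m>k-5}(m-k+5)|u_m|$. The projection of the middle term is $dF(\tu_k)u_k$, up to errors $O((2^{-k}|\nabla v|+|v-\tu_k|)H_k)$.

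To bound $P_kF(v)$ at $x$, subtract $dF(v(x))v$, which $P_k$ annihilates. Then write $P_k$ as $2^{-2Nk}\nabla^{2N}$ composed with an integrable kernel. This produces $(dF(v)-dF(v(x)))\nabla^{2N}v$, and products of at least two derivatives of $v$. After scaling, the difference in the first case, and the factor of lowest order in the second, is both $O(E_k)$ and $O(\eps)$. The other factors have total order $N'\ge N$. Put $Z=\sum_{m\le k}2^{N'm}K_{2^m}*|u_m|$. For $1\le b<N'$,
\[
|\nabla^bv|\lesssim\sum_m2^{bm}\min(1,2^{-N'm}Z)\lesssim Z^{b/N'},
\]
and $|\nabla^{N'}v|\lesssim Z$. So their product is $O(Z)=O(2^{N'k}H_k)$.

We have shown that $P_kF(u)=dF(\tu_k)u_k$ up to acceptable errors. The case $F=\Pi$ allows us to replace $u_k$ by $e_ke_k^*u_k$. Finally $e_k^*u_k-z_k=[e_k^*,\tP_k]u_k=O(2^{-k}|\nabla e_k||u_k|)$.
\end{proof}

\begin{lemma}\label{EH}
We have $\|H_k\|_{L^\infty L^2\cap L^4}\lesssim2^{-k}\min(c_k,d_k)$ and
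\begin{equation}\label{L4s}
\|\nabla u\|_{L^4}+2^l\|E_l\|_{L^4}+\|\nabla G_l\|_{L^4}+2^{-l}\|\partial_tG_l\|_{L^4}\lesssim\eps.
\end{equation}
For $l\le k$, uniformly under translations of each factor,
\begin{equation}\label{EB}
\begin{split}
\|E_l\|_{B_k}&\lesssim c_l2^{-(l+k)/2},\\
\|E_lH_k\|_{L^2}&\lesssim(c_l+\eps2^{l-k})2^{-(l+k)/2}2^{-k}d_k.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be a translation invariant lattice seminorm dominated by the $L^\infty L^2\cap L^4$ norm. Lemma \ref{linz} gives $\|u_k\|\lesssim\|z_k\|+\eps\sum_m\omega(m-k)\|u_m\|$. Let $\omega'(j)=\min(2^{j/8},2^{(N-1)j})$, so that $\omega'*\omega\lesssim\omega'$. We sum against $\omega'$ and absorb the last term, which is finite by smoothness. This gives
\begin{equation}\label{lattice}
\|H_k\|\lesssim\sum_m\omega'(m-k)\|z_m\|.
\end{equation}
The first claim follows, and with it \eqref{out1}. Littlewood--Paley theory then bounds $\nabla u$ in $L^4$.

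Write the equation as
\begin{equation}\label{divform}
\partial_tu=\operatorname{div}(J(u)\nabla u)-\nabla(J(u))\cdot\nabla u.
\end{equation}
The last term is $O(\eps^2)$ in $L^2\cap L^\infty L^1$, so $\|\partial_tu_{\le s}\|_{L^4}\lesssim\eps2^s$. By \eqref{Aform} we get $\|A_0(l)\|_{L^4}\lesssim\eps2^l$. Since $\|\nabla u_{\le m}\|_{L^\infty}\lesssim2^mc_m$, we also have $A_j(l)=O(\sum_{m\le l}2^mc_mH_m)$. Hence $\|A_j(l)\|_{L^4}\lesssim\sum c_m^2$. This proves \eqref{L4s}.

By \eqref{lattice} and Proposition \ref{linear}, $\|H_m\|_{B_k}\lesssim c_m2^{-(m+k)/2}$ for all $m$ and $k$. Summation gives the first bound in \eqref{EB}. For the second, apply \eqref{lattice} to $\|f\|=\sup_h\|E_l(\cdot-h)f\|_{L^2}$. Estimate $E_l$ in $B_m$ when $m\ge l$, and in $L^4$ when $m<l$.
\end{proof}

Let $\varphi$ denote any function with $\|\varphi\|_{L^4}\lesssim\eps$. We call the following expressions \emph{remainders}:
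\begin{gather*}
\sum_{l\le k}O(2^{k+l}E_lE_lH_k),\qquad\sum_{l\le k}O(2^lE_l\varphi H_k),\qquad O(\varphi\varphi H_k),\\
\sum_{m\ge k}O\big(2^m(E_k+E_m)\varphi H_m\big).
\end{gather*}
Every remainder $f$ satisfies $\|\D\tP_kf\|_{S_k}\lesssim\eps^22^{-k}d_k$. For the first kind, use both bounds in \eqref{EB} and $\sum_{l\le k}c_l(c_l+\eps2^{l-k})\lesssim\eps^2$. The others are in $L^{4/3}$, and their sums converge thanks to the factors $2^{(l-k)/2}$ and $2^{(k-m)/2}$ from \eqref{EB}.

\subsection*{Step 1: reduction to bilinear terms}
Put $J_m=P_k(J(u))$. The bracket in \eqref{zeq} equals
\begin{equation}\label{bracket}
\sum_{l\le k-C}[P_k,J_l]\Delta u+\big(P_{\le k-C}J(u)-J(\tu_k)\big)\Delta u_k+\sum_{m>k-C}\sum_{m'}P_k(J_m\Delta u_{m'}).
\end{equation}
Taylor's formula about $u_{\le k}(x)$ gives $P_{\le k}J(u)-J(\tu_k)=O(E_kE_k)$. So the middle term is $-\sum_{k-C<m\le k}J_m\Delta u_k$ plus a remainder.

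In the second line of \eqref{zeq} we use \eqref{de}. By \eqref{Aform},
\[
|A_j(k)|+2^{-k}|\nabla A_j(k)|=\sum_{l\le k}O(2^lE_lE_l),\qquad A_0(k)=\sum_{l\le k}O(2^lE_l\varphi).
\]
These give remainders, as do the terms $O(|\nabla G_k|^2)$ in $\Delta e_k$. By \eqref{divform} and \eqref{osc},
\[
\partial_tu_{\le k}=\sum_{l\le k}\big(J(\tu_l)\Delta u_l+O(2^lE_l\varphi)\big)+O(\varphi\varphi).
\]
Thus, up to remainders, the second line of \eqref{zeq} is
\begin{equation}\label{second}
\sum_{l\le k}\Big(-2i\,(\Gamma(G_k)[\partial_ju_l])^*\partial_ju_k+(\Gamma(G_k)[J(\tu_l)\Delta u_l])^*u_k-i(\Gamma(G_k)[\Delta u_l])^*u_k\Big).
\end{equation}

Each term in \eqref{bracket} and \eqref{second} is an average of products of translates of two pieces $P_{k_1}F_1(u)$ and $P_{k_2}F_2(u)$. It carries a smooth coefficient depending on $G$, and a power of $2$ which we call its size. Let $l=\min(k,k_1,k_2)$. The kernels are real and are concentrated at distance $O(2^{-l})$. The size is $O(2^{k_1+k_2-k+l})$, with two exceptions: the commutators in \eqref{bracket}, and the first term in \eqref{second} for $l\le k-C$. These have size $2^{k+l}$.

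\subsection*{Step 2: freezing the coefficients}
Apply Lemma \ref{linz} to both pieces. Then use \eqref{osc} to evaluate every coefficient at $(\tu_l,e_l)(x)$. Finally, project the resulting coefficient to frequencies $|\xi|\le c2^l$; this changes it by $O(E_l)$.

If the larger input frequency is comparable to $2^k$, the errors are $O(2^{k+l}(E_l+E_k)H_lH_k)$. If both input frequencies are comparable to $2^m\gg2^k$, they are $O(2^{2m}(E_k+E_m)H_mH_m)$. All of these sum to remainders. What is left consists of averages of terms $a\,z_{k_1}^\pm z_{k_2}^\pm$, with translated factors and with the same sizes. By \eqref{L4s}, $a$ is a coefficient at frequency $2^l$.

\subsection*{Step 3: conclusion}
For the terms of size $O(2^{k_1+k_2-k+l})$, Proposition \ref{quad}(a) gives the bound
\[
2^{-k}\Big(\sum_{l\le k}2^{(l-k)/10}c_ld_k+\sum_{m\ge k}2^{(k-m)/10}c_md_m\Big)\lesssim\eps2^{-k}d_k.
\]
By \eqref{anti}, the exceptional terms are antilinear in the high frequency factor. If $\check p_k$ is the kernel of $P_k$, then
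\[
[P_k,J_l]f(x)=-\int\!\!\int_0^1\check p_k(h)\,h\cdot\nabla J_l(x-\theta h)f(x-h)\,d\theta\,dh.
\]
So both exceptional sums are averages of expressions $2^k\sum_la_lv_l^\pm\bar z_{k'}$, against measures independent of $l$. Here $v_l$ is a translate of $\nabla\tP_lz_l$. Proposition \ref{quad}(b) bounds them by $\eps2^{-k}d_k$. Since $\|z_k(0)\|_{L^2}\lesssim\|P_ku_0\|_{L^2}$, this proves \eqref{out2}.\qed

\section{The linear estimates: proof of Proposition \ref{linear}}

We start with an interaction identity of the kind used by Planchon and Vega \cite{PV}.

\begin{lemma}\label{bil}
Let $u$ and $v$ have spatial frequencies $\approx2^k$ and $\approx2^l$, where $l\le k-C$. If $\lambda\le2^l$, then
\[
\int(K_\lambda*|u|^2)|v|^2\lesssim\lambda2^{-k}\,Y_{c2^k}(u)^2\,Y_{c2^l}(v)^2.
\]
\end{lemma}

\begin{proof}
It suffices to treat $P_qu$ and $P_{q'}v$ for one pair of squares. Take currents for them, undo the normalizations, and mollify. Let $s$ be the coordinate along $\xi_q$, and integrate in the orthogonal direction. We obtain densities and fluxes with
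\[
\partial_t\rho+\partial_sj=\sigma+\partial_s^2B,\qquad|B|\lesssim\rho,\qquad j\gtrsim2^k\rho.
\]
The same holds for $\rho'$, except that $|j'|\lesssim2^l\rho'$. Let $\Theta(s)=\arctan(\lambda s)$. The time derivative of $\iint\Theta(s-s')\rho(s)\rho'(s')$ is
\[
\iint\Theta'(s-s')(j\rho'-\rho j')+\Theta''(s-s')(B\rho'+\rho B'),
\]
plus terms whose time integral is $O(\|\sigma\|\|\sigma'\|)$. Since $|\Theta''|\lesssim\lambda\Theta'$, we get $2^k\int\iint\Theta'\rho\rho'\lesssim\|\sigma\|\|\sigma'\|$. It remains to note that $K_\lambda(x)\lesssim\lambda\Theta'(s)$.
\end{proof}

We prove \eqref{L43} and \eqref{Bk} together. By scaling take $k=0$. For \eqref{Bk} we may assume $l\le-C$ and $\|v\|_{S_l}=1$. Lemma \ref{bil} with $\lambda=2^l$ bounds the first half of the $B_0$ norm. Let $u=\D\tP_0f$, continued to $\R$ as a solution. We consider two cases: either $\|f\|_{L^{4/3}}=\kappa$, or $f=Fv$ with $\|F\|_{L^2}=1$ and $\kappa=2^{l/2}$. By duality, $\|u\|_{V^2}\lesssim\kappa$ in both.

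Fix $\lambda\le c$. For $L\ge1$, Bernstein's inequality gives $L^{1/2}\|Q_Lu\|_{L^2}\lesssim L^{-1/4}\kappa$. Hence $\|Q_{>\lambda}u\|_{U^2}\lesssim\kappa\log(1/\lambda)$. Let $\KK$ be the weight of a space-time cube of side $\lambda^{-1}$. Apply \eqref{Y1} to $Q_{\le\lambda}u$ and use (W1)--(W3). In the pairing we may replace $1_IQ_{\le\lambda}u$ by $1_Iu$, because $\|Q_{>\lambda}u\|_{L^2}\|Q_{\le\lambda}\tP_0f\|_{L^2}\lesssim\kappa^2$. We obtain
\begin{equation}\label{Ycubic}
Y_\lambda(1_Iu)^2\lesssim\kappa^2\log^2(1/\lambda)+\int|f||W|.
\end{equation}
Here $W$ has frequency $\approx1$ and modulation $O(\lambda)$, and
\[
K_\lambda*|W|^2\lesssim\KK*|W|^2\lesssim\KK*|1_Iu|^2.
\]

Let $\psi$ be a band-limited bump adapted to a cube of side $\lambda^{-1}$. Strichartz's inequality gives $\|\psi W\|_{L^4}\lesssim\lambda^{1/2}\|\psi W\|_{L^2}$. Summing fourth powers over cubes,
\begin{equation}\label{W4}
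\|W\|_{L^4}\lesssim\lambda^{-1/4}\|u\|_{L^4}\lesssim\lambda^{-1/4}\kappa.
\end{equation}
With \eqref{Ycubic} this proves \eqref{L43}.

For $f=Fv$ put $Y=\kappa+Y_c(1_Iu)$, which is finite since $f\in L^1L^2$. If $2^l\le\lambda$, Lemma \ref{bil} gives $\|Wv\|_{L^2}^2\lesssim2^lY^2$. If $2^l>\lambda$, then $|v|^2\lesssim(2^l/\lambda)^2K_\lambda*|v|^2$, and the lemma gives $\|Wv\|_{L^2}^2\lesssim2^{2l}\lambda^{-1}Y^2$. Also \eqref{W4} gives $\|Wv\|_{L^2}^2\lesssim\lambda^{-1/2}Y^2$. Taking the geometric mean of the last two bounds, we find in all cases
\[
Y_\lambda(1_Iu)^2\lesssim\lambda^{-3/8}\kappa Y.
\]
The choice $\lambda=c$ gives $Y\lesssim\kappa$, and \eqref{Bk} follows.\qed

\section{A Kakeya inequality on sparse sets of times}\label{kak}

Let $V_1=(1,1,0)$, $V_2=(1,0,1)$ and $V_3=(1,0,0)$. In this section $T^1,T^2,T^3$ are integrable positive semidefinite tensors, with densities $\rho_i$, such that
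\begin{equation}\label{std}
\partial_\beta T^i_{\alpha\beta}=\sigma^i_\alpha+\partial_j\partial_kB^i_{\alpha jk},\quad|T^i|+|B^i|\lesssim\rho_i,\quad|T^i_{0\cdot}-\rho_iV_i|\le\rho_i/20.
\end{equation}
We write $M_r$ for the average over a space-time ball of radius $r$, and $\KK_r$ for the weight of a cube of side $r$.

Serre's inequality \cite{Se} states that
\[
\int_{\R^3}(\det T)^{1/2}\lesssim\|\Div T\|^{3/2}
\]
for every integrable positive semidefinite symmetric $T$ whose divergence is a finite measure. A positive semidefinite tensor dominates $\rho^{-1}T_{0\cdot}\otimes T_{0\cdot}$. So if $|T^i_{0\cdot}-\rho_iV_i|\le\rho_i/10$, then $\det(\sum_iT^i)\gtrsim\rho_1\rho_2\rho_3$. After multiplying each tensor by a constant, we get
\begin{equation}\label{serre}
\int(\rho_1\rho_2\rho_3)^{1/2}\lesssim\prod_i\|\Div T^i\|^{1/2}.
\end{equation}

\begin{proposition}\label{kakeya}
Assume \eqref{std}.

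(a) For every ball $\mathcal B$ of radius $R\ge2$,
\[
\int_{\mathcal B}\prod_i(M_1\rho_i)^{1/2}\lesssim(\log R)^C\prod_i\|\sigma^i\|^{1/2}.
\]

(b) Let $D:\R\to[1,\infty)$ satisfy $|D'|+D|D''|\lesssim1$ and $\int D^{-11/10}dt\lesssim1$. Let $r=D^\gamma$, where $0<\gamma\le1/4$. Then
\[
\int\prod_i(\KK_{r(t)}*\rho_i)^{1/2}(t,x)\,dx\,dt\lesssim_\gamma\prod_i\|\sigma^i\|^{1/2}.
\]
\end{proposition}

\begin{proof}
Add to $T^i$ the tensor $V_i\otimes V_i\int_0^\infty|\sigma^i|(\cdot-sV_i)\,ds$. This preserves \eqref{std}, in the sense of measures, and changes the source by $|\sigma^i|V_i$. The mass on each time slice is still $O(\|\sigma^i\|)$. In addition we now have $RM_R|\sigma^i|\lesssim M_{3R}\rho_i$ for all $R$.

Let $1\le r\lesssim R\lesssim r^2$. Mollify $T^i$ at scale $r$ and cut it off at scale $R$. The resulting divergence is bounded by local averages of $|\sigma^i|+(R^{-1}+r^{-2})\rho_i$. So \eqref{serre} gives the pointwise inequality
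\begin{equation}\label{step}
M_R\Big(\prod_i(M_r\rho_i)^{1/2}\Big)\lesssim\prod_i(M_{CR}\rho_i)^{1/2}.
\end{equation}
After $O(\log\log R)$ iterations we reach a scale $R'\ge R$, at which $M_{R'}\rho_i\lesssim R'^{-2}\|\sigma^i\|$. This proves (a).

For (b), decomposing the weights dyadically bounds the integrand by
\[
\sum_{s\ge0}2^{-20s}\prod_i(M_{r_s(t)}\rho_i)^{1/2},\qquad r_s=2^sD_s^\gamma,\quad D_s=D+C_*2^{4s}.
\]
The constant $C_*$ is chosen below. Fix $s$ and put $R(t)=D_s(t)^{3/5}$. Then $r_s\le R\le r_s^{1/\gamma}$, and both functions are essentially constant on the scale $R$. Apply \eqref{step} along a geometric progression from $r_s$ to $R$ with $O(1/\gamma)$ terms, and integrate. It remains to bound $\int\prod_i(M_{C_\gamma R(t)}\rho_i)^{1/2}$.

Let $\varphi\ge0$ be a bump function on $\R^3$ which equals $1$ on the ball of radius $2C_\gamma$. For $y=(t,x)$ put $\Phi_h(y)=y+R(t)h$. Define $\widetilde T^i$ by
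\[
\int\widetilde T^i:\Psi=\int\varphi(h)\int\big(D\Phi_h\,T^i\,D\Phi_h^{\,t}\big):\Psi(\Phi_h)\,dy\,dh.
\]
This tensor is positive semidefinite. If $C_*$ is large, then $|R'|$ is small. So the density of $\widetilde T^i$ is $\gtrsim M_{C_\gamma R(t)}\rho_i$, and its mean direction is within $1/10$ of $V_i$.

For a test field $Z$ with $|Z|\le1$ put $\widetilde Z=\int\varphi(h)D\Phi_h^{\,t}Z(\Phi_h)\,dh$. Then $|\widetilde Z|\lesssim1$ and $|\nabla_x^2\widetilde Z|\lesssim R^{-2}$. By the chain rule,
\[
\Big|\int\widetilde T^i:\nabla Z\Big|\lesssim\Big|\int T^i:\nabla\widetilde Z\Big|+\int|R''|\rho_i\lesssim\|\sigma^i\|\Big(1+\int(R^{-2}+|R''|)\,dt\Big).
\]
The last integral is $O(\int D^{-6/5})=O(1)$. Cutting off in time adds $O(\|\sigma^i\|)$ to the divergence. Now \eqref{serre} completes the proof.
\end{proof}

\section{The quadratic estimates: proof of Proposition \ref{quad}}

\subsection{Nonresonant interactions}
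We first prove (b), with $k=0$. Extend $a_l$ outside $I$ as a constant in time, and write $a_l=a_l'+a_l''$, splitting at time frequency $c$. Then $\|a_l''\|_{L^4}\lesssim2^l$, so \eqref{L43} handles $a_l''$. Put
\[
b'=\sum_la_l'(Q_{\le c}v_l)^\pm,\qquad b''=\sum_la_l'(Q_{>c}v_l)^\pm.
\]
By Littlewood--Paley theory, $\|b'\|_{L^4}+\|b''\|_{L^2}\lesssim(\sum\|v_l\|_{S_l}^2)^{1/2}$. The terms $b''\bar w$ and $b'\overline{Q_{>c}w}$ are in $L^{4/3}$. The term $\tP_0(b'\overline{Q_{\le c}w})$ is in $L^2$ and has modulation $\gtrsim1$, so its Duhamel integral is in $U^2$. This proves (b).

For (a), rescale so that $\mu=1$ and write $n=\nu$. Decompose the two inputs and the output into squares $q_1,q_2,q_3\in\mathcal Q_c$. There are $O(1)$ choices for the square of lowest frequency, and each of the other two determines the third up to $O(1)$ choices. We omit the harmless operator $\tP_k$.

Pair the product with a test function. If the three factors have the same conjugation sign, the resonance function has size $n^2$. Otherwise let $\xi$ and $\eta$ be the centers of the two squares with equal signs. The third center is $\xi+\eta+O(c)$, and the resonance function is $2\xi\cdot\eta+O(cn)$. Since $|\xi||\eta|\gtrsim n$, at least one of the following holds, with constants independent of $c$:
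\begin{itemize}
\item the triple is \emph{nonresonant}: the resonance function has size $\gtrsim n$;
\item the triple is \emph{transversal}: the three centers span a triangle of area $\approx n$.
\end{itemize}
We assign each triple to one class.

By (W1) and the Cauchy--Schwarz inequality, the sum over nonresonant triples obeys H\"older's inequality for exponents $\ge2$. We argue as in (b), splitting at time frequency and modulation $cn$. The high time frequency part of $a$ has $L^4$ norm $O(n^{-1})$. A high modulation input has $L^2$ norm $O(n^{-1/2})$. In the remaining case the output is in $L^2$ with modulation $\gtrsim n$. So these triples contribute $O(n^{-1/2}\|v_1\|_{V^2}\|v_2\|_{V^2})$.

\subsection{Transversal interactions}
Fix a transversal triple $\q=(q_1,q_2,q_3)$ with centers $\xi_i$. Let $\Lambda$ be the matrix with columns $2(\xi_1-\xi_3)$ and $2(\xi_2-\xi_3)$. Then $|\det\Lambda|\approx n$ and $\|\Lambda^{-1}\|\lesssim1$. In the coordinates
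\[
(t,x')=(t,\Lambda^{-1}(x-2t\xi_3))
\]
the vectors $(1,2\xi_i)$ become $V_i$. Currents attached to $q_i$, or to squares within $O(c)$ of it, satisfy \eqref{std}. From now on balls and the weights $\KK_R$ refer to these coordinates. Taking the Jacobian into account, Proposition \ref{kakeya}(b) becomes
\begin{equation}\label{kak2}
\int\prod_i(\KK_{r(t)}*F_i)^{1/2}\,dx\,dt\lesssim n^{-1/2}\prod_i|F_i|_{q_i}^{1/2}.
\end{equation}
An \emph{$R$-wave over $q$} is a function with spatial spectrum in $50q$ and modulation $O(R^{-1})$.

\begin{lemma}\label{loc}
Let $R\ge n/c$, let $w_i$ be $R$-waves over $q_i$, and let $\mathcal B$ be a ball of radius $R$. Put $X=\int_{\mathcal B}\prod_i(\KK_R*|w_i|^2)^{1/2}$. Then
\[
\int_{\mathcal B}|w_1w_2w_3|\lesssim(\log R)^CX,\qquad\Big|\int b\,w_1^\pm w_2^\pm w_3^\pm\Big|\lesssim X,
\]
for every $b$ supported in $\mathcal B$ with $|\partial^\alpha_{t,x'}b|\lesssim R^{-|\alpha|}$.
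\end{lemma}

\begin{proof}
We use the measure $dx'dt$. Multiply $w_i$ by a positive band-limited bump adapted to $\mathcal B$. It then suffices to prove the bounds with $X=R^{-3/2}\prod\|w_i\|_{L^2}$.

In the frequency variables $\zeta_j=\tau+2\xi_j\cdot\xi$, the paraboloid over $q_i$ is the graph $\zeta_i=|\xi_i|^2-|\xi-\xi_i|^2$. It has slope $O(c)$ and bounded second derivatives, and it lies in a slab $\zeta_i=\text{const}+O(1)$.

Bernstein's inequality along $V_i$ and the Loomis--Whitney inequality give $M_1|w_1w_2w_3|\lesssim\prod_i(\KK_1*|w_i|^2)^{1/2}$. The first claim now follows from \eqref{Y3} and Proposition \ref{kakeya}(a).

For the second we use the following theorem \cite{BCW,BHT}. If $\Sigma_1,\Sigma_2,\Sigma_3\subset\R^3$ are uniformly transversal graphs, with bounded diameters and bounded $C^2$ norms, then $\|f*g\|_{L^2(\Sigma_3)}\lesssim\|f\|_{L^2(\Sigma_1)}\|g\|_{L^2(\Sigma_2)}$. The constant does not change when the surfaces are translated. Expand $b$, divided by the three bumps, into plane waves, and cut the frequency supports into unit cubes. Foliating their $R^{-1}$-neighborhoods gives the bound for each triple of cubes. Since the $i$-th surface lies in a unit slab in $\zeta_i$, the discrete Loomis--Whitney inequality sums these bounds.
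\end{proof}

The next lemma is where curvature enters.

\begin{lemma}\label{sparse}
Let $v,w$ have $V^2$ norms at most $1$ and spectra in $50q_i$ and $50q_{i'}$, where $i\ne i'$. For $0<\eta\le1/(2n)$ there is a set $F$ of $O(\eta^{-C})$ times such that
\[
\|v(\cdot-h)w(\cdot-h')\|_{L^2(\operatorname{dist}(t,F)\ge1)}\lesssim\eta
\]
for all $h,h'\in\R^{1+2}$ with $|h|,|h'|\le\eta^{-1}$.
\end{lemma}

\begin{proof}
Up to errors $O(\eta)$ in $L^4$, each of $v,w$ is piecewise a free wave with $O(\eta^{-C})$ pieces. After replacing $\eta$ by a power of it, we may thus assume that both are free waves. Their translates are Lipschitz in $h$ with values in $L^4$, with constant $O(n^2)$. So it suffices to treat a fixed pair $h,h'$ from a net of polynomial size.

The spectra are separated by a distance between $C^{-1}$ and $Cn$. Tao's theorem \cite{Ta2} bounds the product of two $L^2$ free waves with separated bounded spectra in $L^r(\R^{1+2})$, for every $r>5/3$. After rescaling it gives $\|vw\|_{L^{9/5}}\lesssim n^C$. By Bernstein's inequality,
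\[
\sum_{m\in\mathbb Z}\|vw\|_{L^2([m,m+1]\times\R^2)}^{9/5}\lesssim n^C.
\]
At most $O(n^C\theta^{-9/5})$ of these norms exceed $\theta$. The squares of the others sum to $O(n^C\theta^{1/5})$. Take $\theta$ to be a large power of $\eta$.
\end{proof}

We can now prove the main trilinear estimate. All sums over $\q$ run over the $O(n^2)$ transversal triples.

\begin{lemma}\label{tri}
Let $v_1,v_2,v_3$ be supported in $I$, with $\|v_i\|_{V^2}+Y_c(v_i)\le1$, and let $R_0=2^{j_0}\ge n/c$. Put $g_\q=a\,(P_{q_1}v_1)^\pm(P_{q_2}v_2)^\pm$. There is a partition of unity $(\chi_j)_{j\ge j_0}$ on $I$ such that
\begin{gather}
\sum_\q\|\chi_jg_\q\|_{L^2}\lesssim2^{-10j}\qquad(j>j_0),\label{t1}\\
\sum_\q\sum_{j\ge j_0}\Big|\int\chi_jg_\q\overline{W_{\q,j}}\Big|\lesssim n^{-1/2}(\log R_0)^C.\label{t2}
\end{gather}
The second bound holds when $W_{\q,j}=P_{q_3}v_3$. It also holds when the $W_{\q,j}$ are arbitrary $2^j$-waves over $q_3$ with
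\begin{equation}\label{Wdom}
\KK_{2^j}*|W_{\q,j}|^2\lesssim\KK_{2^j}*|P^\sharp_{q_3}v_3|^2.
\end{equation}
\end{lemma}

\begin{proof}
\emph{The partition.} Fix a large constant $C_1$. For $j>j_0$ apply Lemma \ref{sparse} with $\eta=2^{-C_1j}$, for all $\q$, to all pairs with different indices among the functions $P_{q_i}v_i$ and $P^\sharp_{q_3}v_3$. Let $F_j$ be the union of the resulting sets and the endpoints of $I$. Then $\#F_j\lesssim2^{C_2j}$ for some $C_2\ge1$. Put $M=100C_2$ and
\[
D(t)=\inf_{j>j_0}\big(2^{M(j-2)}+\operatorname{dist}(t,F_j)\big).
\]
This function is $1$-Lipschitz, and $\int D^{-11/10}\lesssim\sum_j2^{C_2j}2^{-M(j-2)/10}\lesssim1$. Replace it by a comparable smooth function with $|D^{(m)}|\lesssim D^{1-m}$, and put $r=D^{1/M}$. Then \eqref{kak2} holds for this $r$, and $r\gtrsim R_0$.

Let $\chi_j$ be a smooth dyadic partition in the variable $r$, restricted to $I$. We take $\chi_j$ supported in $2^{j-1}\le r\le2^{j+1}$ for $j>j_0$, and $\chi_{j_0}$ supported in $r\le2^{j_0+1}$. Within distance $O(2^j)$ of the support of $\chi_j$ we have $r\approx2^j$. For $j>j_0$ we also have $\operatorname{dist}(t,F_j)\gtrsim2^{M(j-1)}$ there. This gives \eqref{t1}.

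\emph{The terms $j>j_0$.} Consider the functions $Q_{\le2^{-j}}P_{q_i}v_i$ and the $2^j$-waves $W_{\q,j}$. By Bernstein's inequality, (W1) and \eqref{Wdom}, their squares are bounded by $2^{Cj}\KK_{2^j}*|P_{q_i}v_i|^2$ or $2^{Cj}\KK_{2^j}*|P^\sharp_{q_3}v_3|^2$, with $C$ absolute. So they have $L^4$ norm $O(2^{Cj})$. Moreover, on the support of $\chi_j$, the product of any two factors with different indices, truncated in modulation or not, has $L^2$ norm $O(2^{(C-C_1)j})$. Here we use Lemma \ref{sparse} for translations up to $2^{C_1j}$, and the $L^4$ bounds and the decay of $\KK_{2^j}$ for larger ones.

Since $\|Q_{>2^{-j}}v_i\|_{L^2}\lesssim2^{j/2}$, we may replace every $v_i$ by $Q_{\le2^{-j}}v_i$. We may also replace $a$ by its average against a bump supported in a ball of radius $2^j$. Indeed, on the support of $\chi_j$ the difference has $L^4$ norm $O(n2^j)$. If $C_1$ is large, all these errors sum over $\q$ and $j$ to $O(R_0^{-1})$.

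The second bound in Lemma \ref{loc} now applies on balls of radius $2^j$. Summing over these balls and over $j$ gives the left side of \eqref{kak2}, with $F_i=|P_{q_i}v_i|^2$ for $i=1,2$ and $F_3=|P^\sharp_{q_3}v_3|^2$. The Cauchy--Schwarz inequality in $\q$ gives the total $O(n^{-1/2})$.

\emph{The term $j=j_0$.} Modulations above a large power of $R_0$ are negligible, by the $L^2\times L^4\times L^4$ bound. Cut the rest of $v_i$ into slabs of modulation width $R_0^{-1}$:
\[
Q_{\le1/R_0}v_i+\sum_{m}e^{imt/R_0}v_i^m,\qquad\sum_mR_0^{-1/2}\|v_i^m\|_{L^2}\lesssim\log R_0.
\]
Here $v_i^m$ has modulation $O(R_0^{-1})$. The bound holds because each dyadic range of $m$ contributes $O(\|v_i\|_{V^2})$. By \eqref{Y3}, $\sum_mY_c(v_i^m)\lesssim\log R_0$. For each choice of slabs, apply the first bound in Lemma \ref{loc}, and then \eqref{kak2}. For the central slab use (W1) to return to the density of $v_i$. Summing in $\q$ as before proves \eqref{t2}.
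\end{proof}

\subsection{End of the proof}
Let $f=\sum_\q P_{q_3}g_\q$ and $u=\D f$, continued to $\R$ as a solution. Normalize $\|v_i\|_{V^2}+Y_c(v_i)=1$ for $i=1,2$. Given $\lambda\le c2^k$, put $\lambda_0=\min(\lambda,c)$ and $R_0=(n/\lambda_0)^2$. We write $\kappa$ for quantities of the form $n^{-1/2}(\log R_0)^C$. Applying \eqref{t2} with $v_3$ in the unit ball of $U^2$ gives $\|u\|_{V^2}\lesssim\kappa$.

Now take the partition of Lemma \ref{tri} for $v_3=1_Iu$, suitably normalized. This is possible because $f\in L^1L^2$, so that $Y_c(1_Iu)<\infty$. Put
\[
f'=\sum_{j\ge j_0}Q_{\le2^{-j}}(\chi_jf),\qquad u''=Q_{>1/R_0}u+\sum_{j>j_0}\LL^{-1}(Q_{\le1/R_0}-Q_{\le2^{-j}})(\chi_jf).
\]
Then $u'=u-u''$ solves $\LL u'=f'$. The $V^2$ bound, the bound $\|f\|_{L^2}\lesssim1$ and \eqref{t1} give
\[
\|u''\|_{U^2}+R_0^{-1/2}\|u''\|_{L^2}+R_0^{1/2}\|f'\|_{L^2}+R_0\|f'\|_{U^2}\lesssim\kappa.
\]
Apply \eqref{Y2} to $u'$. In its last sum we may replace $u'$ by $u$, at the cost $\|u''\|_{L^2}\|f'\|_{L^2}\lesssim\kappa^2$. By (W1) and (W2),
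\[
Y_\lambda(1_Iu)^2\lesssim\kappa^2+\sum_\q\sum_{j\ge j_0}\big[1_IP^\sharp_{q_3}u,\;Q_{\le2^{-j}}P_{q_3}(\chi_jg_\q)\big]_{\KK_{2^j}}.
\]
By (W3) and (W1), this sum is bounded by the left side of \eqref{t2}, for some waves satisfying \eqref{Wdom} with $v_3=1_Iu$. Hence
\[
Y_\lambda(1_Iu)^2\lesssim\kappa\big(\kappa+Y_c(1_Iu)\big).
\]
Taking first $\lambda=c$, and then general $\lambda$, we obtain
\[
Y_\lambda(1_Iu)\lesssim n^{-1/2}\big(\log(2^kn/\lambda)\big)^C.
\]
Thus $\|u\|_{S_k}\lesssim n^{-1/2}(\log2n)^C$. Finally we undo the normalization. Since $\|v_i\|_{V^2}+Y_c(v_i)\lesssim n^{3/16}\|v_i\|_{S_{k_i}}$, the total factor is
\[
n^{-1/2+3/8}(\log2n)^C\lesssim n^{-1/10}.
\]
This proves Proposition \ref{quad}.\qed

\end{document}
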